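\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\GUE}{\mathrm{GUE}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\title{Bulk universality for 1d block band matrices\\ by a Schur complement recursion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Hermitian Gaussian band matrices of size $N=nW$, built from $W\times W$ blocks with variance profile $J=W^{-1}(I+\beta\Delta)$. We give a short proof that all their bulk correlation functions converge to those of the GUE whenever $W/n\to\infty$, that is, $W\gg\sqrt N$. This contains the theorem of M.~Shcherbina and T.~Shcherbina, who treated the second correlation function for $W\ge Cn\log^5n$ by a supersymmetric transfer operator. We eliminate the blocks one at a time at a real energy, control the elimination by one supermartingale, and identify the local spectrum with that of a single $W\times W$ deformed GUE.
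\end{abstract}

\section{Introduction}

A random band matrix (RBM) is an $N\times N$ Hermitian matrix with independent entries, up to symmetry, which vanish at distances much larger than $W$ from the diagonal. It resembles a Wigner matrix for $W\sim N$ and a random Schr\"odinger operator for $W\sim1$. The passage from one behaviour to the other is a standard model of the Anderson transition.

This passage is invisible in the global spectrum, whose density for $W\gg1$ is always
\[
\rho(E)=(2\pi)^{-1}\sqrt{4-E^2},\qquad E\in[-2,2].
\]
It appears on the scale $1/N$, in the correlation functions $R_k$ of the eigenvalues $\lambda_j$:
\begin{equation}\label{R}
\E\sum_{j_1,\dots,j_k\ \mathrm{distinct}}\varphi(\lambda_{j_1},\dots,\lambda_{j_k})=\int_{\mathbb R^k}\varphi(x)R_k(x)\,dx .
\end{equation}
One says that Wigner--Dyson statistics hold at $E\in(-2,2)$ if
\begin{equation}\label{Un}
\frac1{(N\rho(E))^{k}}R_k\Big(E+\frac{\xi_1}{N\rho(E)},\dots,E+\frac{\xi_k}{N\rho(E)}\Big)\longrightarrow
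\det\Big\{\frac{\sin\pi(\xi_i-\xi_j)}{\pi(\xi_i-\xi_j)}\Big\}_{i,j=1}^k
\end{equation}
weakly, i.e.\ after integration against continuous functions of compact support. According to \cite{CMI,FM}, in one dimension this should be true for $W\gg\sqrt N$, while the statistics should be Poisson for $W\ll\sqrt N$.

Universality was proved for $W\sim N$ in \cite{BEYY} and for $W\ge N^{3/4+c}$ in \cite{BYY}. M.~Shcherbina and T.~Shcherbina \cite{SS} reached the conjectured threshold, up to a logarithm, for $k=2$ and the block model defined below. Their proof is a spectral analysis of a $70\times70$ matrix of integral operators which comes from a supersymmetric representation. Yau and Yin \cite{YY} obtained universality for $W\ge N^{1/2+c}$ from a hierarchy of equations for resolvent loops, and Erd\H{o}s and Riabov \cite{ER} extended this to general profiles and entry distributions. For a periodic block model, Ghosal and Remy \cite{GR} recently proved quantum unique ergodicity under the sole condition $W^2/N\to\infty$. They also constructed the limiting process for $N/W^2\to\tau$ and showed that it tends to the sine process as $\tau\to0$. For the localized side see \cite{Sc,PSSS,Dr,FZ}.

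Our aim is an elementary proof of the theorem of \cite{SS}. The model is a Wegner orbital model \cite{We}. The Hermitian matrix $H$ of size $N=nW$ has centered Gaussian entries $H_{jk,ab}$, where $1\le j,k\le n$ and $1\le a,b\le W$, with
\begin{equation}\label{H}
\E\,H_{j_1k_1,a_1b_1}H_{j_2k_2,a_2b_2}=\delta_{j_1k_2}\delta_{j_2k_1}\delta_{a_1b_2}\delta_{b_1a_2}J_{j_1k_1},
\qquad J=W^{-1}(I+\beta\Delta).
\end{equation}
Here $\Delta$ is the discrete Laplacian on $\{1,\dots,n\}$ with Neumann boundary conditions, and $\beta>0$ is fixed (for $\beta=0$ the blocks decouple).

\begin{theorem}\label{t:main}
Let $0<\beta<1/2$ and $E\in(-2,2)$. If $n\ge2$ and $W/n\to\infty$, then the matrices (\ref{H}) satisfy (\ref{Un}) for every $k\ge1$. In particular, for $0<\beta<1/4$ and $n,W\to\infty$ with $W\ge Cn\log^5n$, we have, weakly,
\[
(N\rho(E))^{-2}R_2\Big(E+\frac{\xi_1}{N\rho(E)},E+\frac{\xi_2}{N\rho(E)}\Big)\longrightarrow1-\frac{\sin^2\pi(\xi_1-\xi_2)}{\pi^2(\xi_1-\xi_2)^2}.
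\]
\end{theorem}

The second assertion is Theorem 1.1 of \cite{SS}. The convergence there is also weak, and is obtained by testing against Poisson kernels. We explain at the end of this section why such test functions are covered.

The argument is as follows. Eliminating the first $n-1$ blocks from $H-x$ leaves a $W\times W$ matrix $K_n(x)+A_n$, where the last diagonal block $A_n$ is independent of $K_n$. The eigenvalues of $H$ are the values of $x$ at which an eigenvalue of this matrix crosses zero. If the eigenvalues near zero all move with speed close to $n$, then the spectrum of $H$ near $E$ is a rescaled copy of the spectrum of $K_n(E)+A_n$ near zero. This is the mean-field reduction of \cite{BEYY}, and the difficulty is to find the speeds.

To find them we place $-K_j'(x)$ between two resolvents of $K_j(x)$, taken at one fixed non-real point. The resulting positive matrix $Q_j$ satisfies a linear recursion. Each step adds about $1$ to its normalized trace, with a mean relative error $O(1/W)$, so $n\ll W$ steps are harmless. An integration by parts on the sphere then shows that the speeds are close to the normalized trace of $Q_n$. No supersymmetry, local semicircle law or Dyson Brownian motion is needed.

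Several other ingredients are borrowed. The Schur recursion is the usual starting point on the localized side, see \cite{Sc}. The matrix $Q_j$ is a Wigner--Smith time-delay matrix \cite{Sm}. The choice of the non-real point, which replaces the blocks not yet revealed by their mean self-energy, is a spatial analogue of the characteristic flows of \cite{vSW,YY}. The combination of Gaussian integration by parts with the Poincar\'e inequality is the method of \cite{PS}. The joint density of an eigenvalue and its eigenvector, from which Section \ref{s:speed} starts, is the Kac--Rice formula used in \cite{Fy,FSS}. Section \ref{s:sine} follows the steepest descent of \cite{Jo,Sh}, along the curve of \cite{Bi}.

Write $\GUE(\sigma)$ for the law with density proportional to $e^{-W\Tr A^2/2\sigma}$ on $W\times W$ Hermitian matrices, and $\mathcal N(M,I)$ for the number of eigenvalues of $M$ in $I$. Set
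\begin{equation}\label{par}
t=1-\beta,\quad s=1-2\beta,\quad m=\frac{-E+i\sqrt{4-E^2}}2,\quad w=tm,\quad F_K(z)=\frac1W\Tr(K-z)^{-1}.
\end{equation}
Thus $|m|=1$, $E+m=-1/m$ and $\Im m=\pi\rho(E)$. The block $A_n$ has the law $\GUE(t)$. Theorem \ref{t:main} is a consequence of the next two theorems.

\begin{theorem}\label{t:red}
Under the assumptions of Theorem \ref{t:main}, the matrix $K=K_n(E)$ of (\ref{K}) below satisfies $F_K(w)\to m$ in probability. Moreover, for any fixed $u_1<u_2$, with probability tending to one,
\[
\mathcal N\big(H,[E+u_1/N,E+u_2/N)\big)=\mathcal N\big(K+A_n,[u_1/W,u_2/W)\big).
\]
\end{theorem}

\begin{theorem}\label{t:sine}
Let $K$ be deterministic Hermitian $W\times W$ matrices with $F_K(w)\to m$ as $W\to\infty$, and let $\mu_\alpha$ be the eigenvalues of $K+A$, where $A\sim\GUE(t)$. Then the correlation functions of the points $W\rho(E)\mu_\alpha$ converge locally uniformly to the right side of (\ref{Un}).
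\end{theorem}

Apart from textbook facts on Gaussian matrices, we quote two results. One is the determinantal formula (\ref{BHJ}) for the deformed GUE. The other is the Wegner--Minami estimate \cite[Theorem 3]{PSSS}: if $M$ is the sum of a deterministic Hermitian matrix and a block diagonal matrix with $l$ independent $\GUE(1)$ blocks, then for every interval $I$ and every $k\ge1$
\begin{equation}\label{WM}
\E\prod_{i=0}^{k-1}\big(\mathcal N(M,I)-i\big)\le(ClW|I|)^k
\end{equation}
with an absolute constant $C$. After conditioning and rescaling, this applies to $H$ with $l=n$ and to $K+A$ with $l=1$, with $C$ depending only on $\beta$. It holds in the localized regime as well, and serves only as an a priori bound.

To deduce Theorem \ref{t:main}, let $\varphi$ be the indicator of a product of bounded intervals. Form the sum in (\ref{R}) for the points $N\rho(E)(\lambda_j-E)$, and also for the points $W\rho(E)\mu_\alpha$ of $K_n(E)+A_n$. The two sums are given by the same polynomial in the numbers of points in finitely many intervals. They coincide with probability tending to one by Theorem \ref{t:red}, and they are bounded in $L^2$ by (\ref{WM}). Hence their expectations differ by $o(1)$. The conditional expectation of the second sum given $K_n(E)$ is bounded, by (\ref{WM}). By Theorems \ref{t:red} and \ref{t:sine} it converges in probability to the integral of $\varphi$ against the right side of (\ref{Un}). This proves (\ref{Un}).

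Since (\ref{WM}) is uniform in the position of $I$, the convergence extends to continuous test functions bounded by $C\prod_i(1+\xi_i^2)^{-1}$, in particular to products of Poisson kernels.

\section{Representation of the counting function by Schur complements}

The matrix $H$ is block tridiagonal with independent blocks. The blocks $B_j=H_{j,j+1}$ have independent complex Gaussian entries of variance $\beta/W$. The diagonal blocks are $\GUE(s)$ in the interior and $\GUE(t)$ at the two ends. We write $H_{jj}=A_j$ for $j\ge2$, and $H_{11}=A_0+A_1$ with independent $A_0\sim\GUE(\beta)$ and $A_1\sim\GUE(s)$. Then $A_1,\dots,A_{n-1}$ all have the law $\GUE(s)$.

For real $x$ define
\begin{equation}\label{K}
K_1(x)=A_0-x,\qquad M_j(x)=K_j(x)+A_j,\qquad K_{j+1}(x)=-x-B_j^*M_j(x)^{-1}B_j .
\end{equation}
Almost surely these are rational functions of $x$, finite and Hermitian outside a finite set. The matrices $M_j(x)$ are the successive Schur complements of $H-x$. We write $\E_j$ and $\Var_j$ for the conditional mean and variance given $A_0,\dots,A_{j-1},B_1,\dots,B_{j-1}$, which determine $K_j$.

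Let $P_n$ be the projection onto the last block, and let $\mathcal C(x,y)$ be the number of eigenvalues of $H-yP_n$ which are less than $x$. By Sylvester's law of inertia, for $x$ outside a finite set,
\begin{equation}\label{count}
\mathcal C(x,y)=\sum_{j<n}\mathcal N\big(M_j(x),(-\infty,0)\big)+\mathcal N\big(M_n(x),(-\infty,y)\big),
\end{equation}
and the first sum is locally constant there.

The matrices $D_j=-K_j'(x)$ are positive, because
\begin{equation}\label{D}
D_1=I,\qquad D_{j+1}=I+B_j^*M_j^{-1}D_jM_j^{-1}B_j .
\end{equation}
To a Hermitian matrix $K$ and a matrix $D\ge0$ we attach the quantities
\begin{equation}\label{def}
\begin{gathered}
G=(K-w)^{-1},\qquad f=F_K(w),\qquad \eps=|f-m|+W^{-1},\\
Q=G^*DG,\qquad p=tW^{-1}\Tr Q,\qquad q=W^{-1}\|Q\|_{\HS}.
\end{gathered}
\end{equation}
They carry the subscript $j$ when $K=K_j(x)$ and $D=D_j(x)$. In this notation (\ref{D}) becomes
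\begin{equation}\label{Q}
Q_1=G_1^*G_1,\qquad Q_{j+1}=G_{j+1}^*G_{j+1}+T_j^*Q_jT_j,\qquad T_j=(K_j-w)M_j^{-1}B_jG_{j+1}.
\end{equation}

From now on $L\ge1$ is fixed and $W$ is large. The constants $C,c>0$ depend only on $E$, $\beta$, $L$ and the order of any moment involved. For all $K$ we have
\begin{equation}\label{triv}
\|G\|\le C,\qquad W^{-1}\le\eps\le C,\qquad tW^{-1}\Tr G^*G=\Im f/\Im m .
\end{equation}

\section{Proof of Theorem \ref{t:red}}

We use two lemmas, which are proved in Sections \ref{s:step} and \ref{s:speed}. Neither involves $n$. The first describes one step of the recursion.

\begin{lemma}\label{l:step}
Let $K$ be a deterministic Hermitian matrix, with $\eps$ as in (\ref{def}), and let $|x-E|\le L/W$. For $A,B$ distributed as $A_1,B_1$ put
\[
\widetilde K=-x-B^*(K+A)^{-1}B,\quad \tilde f=F_{\widetilde K}(w),\quad T=(K-w)(K+A)^{-1}B(\widetilde K-w)^{-1},\quad X=TT^*.
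\]
Then, for every deterministic matrix $Y$,
\begin{align}
|\E\tilde f-m|&\le C\eps, & \Var\,\tilde f&\le CW^{-2},\label{f}\\
\|\E X-I\|&\le C\eps, & \Var\,\Tr YX&\le CW^{-1}\|Y\|_{\HS}^2.\label{X}
\end{align}
Moreover, there are constants $\theta<1$ and $\delta>0$ such that
\begin{equation}\label{contr}
|\E\tilde f-m|\le\theta\eps+C/W\qquad\text{if }\eps\le\delta .
\end{equation}
\end{lemma}

The second lemma gives the speeds of the eigenvalues.

\begin{lemma}\label{l:speed}
There is a constant $\delta>0$ with the following property. Let $K=K^*$ and $D\ge0$ be deterministic, with $\eps\le\delta$. Let $\mu_\alpha,v_\alpha$ be the eigenvalues and unit eigenvectors of $K+A$, where $A\sim\GUE(t)$. Then
\[
\E\sum_{|\mu_\alpha|\le L/W}\big|(Dv_\alpha,v_\alpha)-p\big|\le Cq+C(\eps+W^{-1/2})\,p .
\]
\end{lemma}

\subsection{Analysis of the recursion}

Let $x\in\mathcal I=[E-L/N,E+L/N]$. We first show that
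\begin{equation}\label{eps}
\E\,\eps_j(x)\le C/W,\qquad j\le n .
\end{equation}
The Stieltjes transform of the semicircle law of variance $\beta$ at the point $E+w$ is the solution $g\in\mathbb C_+$ of $g(E+w+\beta g)=-1$, that is, $g=m$. The classical bounds for the GUE resolvent at a fixed distance from the real axis \cite{PS} therefore give $\E\eps_1^2\le CW^{-2}$. By (\ref{f}), (\ref{contr}) and Chebyshev's inequality, $\Prob\{\eps_j\le\delta<\eps_{j+1}\}\le CW^{-2}$. Hence $\Prob\{\eps_j>\delta\}\le Cn/W^2\le C/W$. Using (\ref{f}) and (\ref{contr}) again we get $\E\eps_{j+1}\le\theta\,\E\eps_j+C/W$, which implies (\ref{eps}).

Next put $X_j=T_jT_j^*$. By (\ref{Q}) and (\ref{triv}),
\[
p_{j+1}=\frac{\Im f_{j+1}}{\Im m}+\frac tW\Tr Q_jX_j,\qquad
\Tr Q_{j+1}^2\le\Tr(Q_jX_j)^2+C\,\Tr Q_jX_j+CW .
\]
In an eigenbasis of $Q_j$, with eigenvalues $d_a\ge0$, we obtain from (\ref{X})
\[
\E_j\Tr(Q_jX_j)^2=\Tr(Q_j\E_jX_j)^2+\sum_{a,b}d_ad_b\Var_j(X_j)_{ab}\le(1+C\eps_j)\Tr Q_j^2+\frac CW(\Tr Q_j)^2 .
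\]
Together with (\ref{f}) and (\ref{X}), these relations give
\begin{gather*}
|\E_jp_{j+1}-p_j-1|\le C\eps_j(1+p_j),\qquad \Var_j\,p_{j+1}\le C(1+q_j^2)/W,\\
\E_jq_{j+1}^2\le(1+C\eps_j)q_j^2+C(1+p_j^2)/W .
\end{gather*}
Set
\[
V_j=n^2+(p_j-j)^2+q_j^2 .
\]
Since $1+p_j\le CV_j^{1/2}$ and $W^{-1}\le\eps_j\le C$, there is a constant $C_0$ such that
\[
\E_jV_{j+1}\le(1+C_0\eps_j)V_j,\qquad V_1\le(1+C_0\eps_1)n^2 .
\]
Thus $V_j\exp\{-C_0\eps_1-C_0\sum_{i<j}\eps_i\}$ is a supermartingale which starts at a value not exceeding $n^2$. Consequently
\begin{equation}\label{Z}
\E\,ZV_j\le n^2\quad(j\le n),\qquad\text{where}\quad Z=Z(x)=\exp\Big\{-2C_0\sum_{i=1}^n\eps_i(x)\Big\}.
\end{equation}
By (\ref{eps}), $\E(1-Z)\le Cn/W$. So (\ref{Z}) yields
\begin{equation}\label{pq}
\E\,Zp_j\le Cn,\qquad \E\,Z\big((p_n-n)^2+q_n^2\big)\le n^2\,\E(1-Z)\le Cn^3/W .
\end{equation}

The weight $Z$ is close to $1$ on all of $\mathcal I$ simultaneously. Indeed, $f_j$ is a rational function of $x$ which is bounded on $\mathbb R$. Since $G_j$ is normal, $|f_j'|=W^{-1}|\Tr G_jD_jG_j|\le p_j/t$. Hence $Z$ is absolutely continuous, $|Z'|\le CZ\sum_jp_j$, and by (\ref{pq})
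\[
\E\sup_{\mathcal I}(1-Z)\le\E(1-Z(E))+Cn^2|\mathcal I|\le Cn/W\to0 .
\]
Combining this with the second bound of (\ref{pq}), we conclude that, in probability,
\begin{equation}\label{chain}
\eps_*:=\sup_{\mathcal I}\eps_n\to0,\qquad \mathcal E:=N\int_{\mathcal I}\Big(\Big|\frac{p_n}n-1\Big|+\frac{q_n}n\Big)dx\to0 .
\end{equation}
In particular, the first assertion of Theorem \ref{t:red} holds.

\subsection{Comparison of the counting functions}

Let $\mu_\alpha(x),v_\alpha(x)$ be the eigenvalues and unit eigenvectors of $M_n(x)$, and put
\[
\mathcal V=N\int_{\mathcal I}\ \sum_{|\mu_\alpha(x)|\le L/W}\Big|\frac{(D_nv_\alpha,v_\alpha)}n-1\Big|\,dx .
\]
On the event $\eps_*\le\delta$, Lemma \ref{l:speed} and (\ref{WM}) give $\E_n\mathcal V\le C\mathcal E+C(\eps_*+W^{-1/2})$. By (\ref{chain}), $\mathcal V\to0$ in probability.

Fix $u\in\mathbb R$ and $\tau\in(0,1)$, and take $L=|u|+1$. Let $\chi$ be a smooth probability density supported in $[-\tau,\tau]$. For $r$ between $0$ and $u$ define
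\[
\Xi(r)=\int\mathcal C\Big(E+\frac rN,\frac{u-r+y}W\Big)\chi(y)\,dy .
\]
For every real $x$ the polynomial $y\mapsto\det(H-x-yP_n)$ is not identically zero. Indeed, for non-real $y$ a null vector must vanish on the last block, and then on all blocks, since the $B_j$ are almost surely invertible. Hence $\Xi$ is continuous, by dominated convergence.

By (\ref{count}), outside a finite set $\Xi(r)$ differs by a locally constant function from
\[
\Tr\Theta\big(WM_n(E+r/N)-u+r\big),\qquad \Theta(y)=\int_y^\infty\chi .
\]
Therefore, with all matrices taken at $x=E+r/N$,
\[
\Xi'(r)=\sum_\alpha\chi(W\mu_\alpha-u+r)\Big(\frac{(D_nv_\alpha,v_\alpha)}n-1\Big).
\]
It follows that $|\Xi(u)-\Xi(0)|\le\mathcal V\sup\chi\to0$ in probability.

Now $\Xi(0)=\mathcal C(E,u/W)$ unless $M_n(E)$ has an eigenvalue within $\tau/W$ of $u/W$. Likewise $\Xi(u)=\mathcal C(E+u/N,0)$ unless $M_n(E+u/N)$ has an eigenvalue within $\tau/W$ of $0$. By (\ref{WM}) these exceptions have probability at most $C\tau$. Since $\mathcal C$ takes integer values and $\tau$ is arbitrary,
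\[
\Prob\big\{\mathcal C(E+u/N,0)=\mathcal C(E,u/W)\big\}\to1 .
\]
Subtracting these identities for $u=u_2$ and $u=u_1$ and using (\ref{count}), we obtain Theorem \ref{t:red}. \hfill$\square$

\section{Proof of Lemma \ref{l:step}}\label{s:step}

Consider the $2W\times2W$ matrices
\[
\cH=\begin{pmatrix}K+A&B\\B^*&-x-w\end{pmatrix},\qquad \cG=\cH^{-1}=\begin{pmatrix}\cG_{11}&\cG_{12}\\ \cG_{21}&\cG_{22}\end{pmatrix},
\]
and put $g_i=W^{-1}\Tr\cG_{ii}$. By the block inversion formula $\cG_{22}=(\widetilde K-w)^{-1}$, so that $\tilde f=g_2$ and $T=-(K-w)\cG_{12}$. The following a priori bound is proved in Section \ref{s:apr}.

\begin{lemma}\label{l:apr}
For every $k$ and all large $W$ we have $\E\|\cG\|^k\le C$, uniformly in $K$.
\end{lemma}

Since $\cH\cG=\cG\cH=I$ and $\|A\|,\|B\|$ have bounded moments, the norms of $(K-w)\cG_{1i}$ and $\cG_{11}(K-\bar w)$ have bounded moments too. The matrix $\cG$ is smooth outside the set $\det B=0$, which has real codimension two. These facts justify the use of the Poincar\'e inequality and of integration by parts.

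From $d\cG=-\cG(d\cH)\cG$ we get $\|d\cG\|_{\HS}+\|dX\|_{\HS}\le\Lambda\|d\cH\|_{\HS}$, where $\Lambda$ has bounded moments. The entries of $A$ and $B$ have variance at most $1/W$. So the Gaussian Poincar\'e inequality gives
\begin{equation}\label{var}
\Var\,g_i\le CW^{-2},\qquad \Var\,\Tr YX\le CW^{-1}\|Y\|_{\HS}^2 .
\end{equation}
Gaussian integration by parts in the two diagonal blocks of $\cH\cG=I$ gives
\begin{equation}\label{SD}
\E\,(K-sg_1-\beta g_2)\cG_{11}=I,\qquad \E\,(x+w+\beta g_1)g_2=-1 .
\end{equation}

\subsection{Analysis of $\E\tilde f$}

Put
\[
g=\E g_1,\qquad h=-(E+w+\beta g)^{-1},\qquad \omega=sg+\beta h .
\]
We have $|g|\le C$, $\Im g\ge0$ and $\Im h=|h|^2(\Im w+\beta\Im g)$. Hence
\begin{equation}\label{om}
c\le|h|\le C,\qquad \Im\omega\ge c,\qquad \Im\omega\ge(s+\beta^2|h|^2)\,\Im g .
\end{equation}
By (\ref{var}), the second equation of (\ref{SD}) gives $\E g_2=h+O(W^{-1})$. The first one then gives $(K-\omega)\E\cG_{11}=I+O(W^{-1})$ in operator norm, and so $g=F_K(\omega)+O(W^{-1})$.

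Let $a=g-m$. Since $E+w+\beta m=-1/m$ and $w=(s+\beta)m$,
\begin{equation}\label{lin}
h-m=\beta mha,\qquad \omega-w=(s+\beta^2mh)a .
\end{equation}
Write $F_K(\omega)-F_K(w)=\kappa(\omega-w)$, where $\kappa=W^{-1}\Tr(K-\omega)^{-1}(K-w)^{-1}$. Then
\begin{equation}\label{stab}
\big|1-\kappa(s+\beta^2mh)\big|\,|a|\le\eps+C/W,\qquad
|\kappa|^2\le\frac{\Im F_K(\omega)}{\Im\omega}\cdot\frac{\Im F_K(w)}{\Im w},
\end{equation}
the second bound being the Cauchy--Schwarz inequality. By (\ref{om}) and the identity $s+\beta^2=t^2$,
\[
|\kappa|^2\le\frac{1+C\eps}{t(s+\beta^2|h|^2)},\qquad |s+\beta^2mh|^2\le t^2(s+\beta^2|h|^2).
\]
Thus $|\kappa(s+\beta^2mh)|^2\le t+C\eps$. As $t<1$, (\ref{stab}) gives $|a|\le C\eps$ for small $\eps$, and for other $\eps$ this bound is trivial. By (\ref{lin}),
\begin{equation}\label{close}
|h-m|+|\omega-w|\le C\eps ,
\end{equation}
which completes the proof of (\ref{f}).

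In view of (\ref{close}), both factors in the bound (\ref{stab}) for $|\kappa|^2$ equal $1/t+O(\eps)$. Hence, for small $\eps$,
\[
|h-m|=\beta|h||a|\le(\theta_0+C\eps)(\eps+C/W),\qquad \theta_0=\frac{\beta}{1-|s+\beta^2m^2|/t}.
\]
Since $|E|<2$, we have $m^2\ne1$. Therefore $|s+\beta^2m^2|<s+\beta^2=t^2$ and $\theta_0<\beta/(1-t)=1$. This proves (\ref{contr}).

\subsection{Analysis of $\E X$}

The identity $\cG-\cG^*=\cG(\cH^*-\cH)\cG^*$ gives $\Im\cG_{11}=(\Im w)\,\cG_{12}(\cG_{12})^*$, where $\Im M=(M-M^*)/2i$. Hence
\[
X=(\Im w)^{-1}\,\Im\big[(K-w)\cG_{11}(K-\bar w)\big].
\]
By the first equation of (\ref{SD}),
\[
\E\,(K-w)\cG_{11}(K-\bar w)=K-\bar w+\E\,(sg_1+\beta g_2-w)\,\cG_{11}(K-\bar w).
\]
By (\ref{var}) and (\ref{close}) we have $\E|sg_1+\beta g_2-w|^2\le C\eps^2$, so the last term has norm at most $C\eps$. Since $\Im(K-\bar w)=(\Im w)I$, we get $\|\E X-I\|\le C\eps$. \hfill$\square$

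\section{Proof of Lemma \ref{l:speed}}\label{s:speed}

By unitary invariance we may assume that $K=\mathrm{diag}\{k_i\}$. Give the vectors $v_\alpha$ independent uniform phases, and define a measure $\nu$ on pairs $(\mu,v)$ by
\[
\nu(\varphi)=\E\sum_{|\mu_\alpha|\le L/W}\varphi(\mu_\alpha,v_\alpha).
\]
Its total mass is at most $C$, by (\ref{WM}). We write $\|\cdot\|_k$ for the norm of $L^k(\nu)$, and set
\[
\langle Y\rangle=(Yv,v),\qquad K_\mu=K-\mu,\qquad \psi=(K-w)v,\qquad r_i=|\psi_i|^2,\qquad R=1+\|\psi\| .
\]
For an eigenvector of $K+A$ we have $\psi=(\mu-w-A)v$, so $R\le C+\|A\|$. Hence there is a constant $R_0$ such that, for each $k$,
\begin{equation}\label{tail}
\nu(R^k\mathbf 1_{R>R_0})\le Ce^{-cW}.
\end{equation}
Since $\langle D\rangle=(Q\psi,\psi)$, our aim is to show that the coordinates of $\psi$ behave like uncorrelated variables of variance $t/W$.

\subsection{Integration by parts}

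Parametrize a Hermitian matrix by an eigenvalue $\mu$, its eigenvector $v$, and the restriction $M'$ to $v^\perp$. A variation $dv\perp v$ changes the off-diagonal block by $(\mu-M')dv$, so the Jacobian is a constant times $\det^2(M'-\mu)$. Integrating the Gaussian density over $M'$, we find that the density of $\nu$ with respect to $d\mu$ and the uniform measure on the sphere is proportional to
\begin{equation}\label{dens}
\exp\Big\{-\frac Wt\Big(\langle K_\mu^2\rangle-\frac12\langle K_\mu\rangle^2\Big)\Big\}P(\mu,v),\qquad P(\mu,v)=\E\,{\det}^2\big((K_\mu+A)|_{v^\perp}\big).
\end{equation}
Here $|_{v^\perp}$ denotes compression to $v^\perp$. Diagonal unitary matrices commute with $K$, so (\ref{dens}) depends on $v$ only through the moduli $|v_i|$. We will not compute $P$. The following bound, proved in Section \ref{s:P}, is enough.

\begin{lemma}\label{l:P}
If $v$ moves with velocity $\dot v\perp v$, then the derivative of $\log P$ is at most $C\sqrt W\,\|K_\mu v\|\,\|\dot v\|$ in absolute value.
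\end{lemma}

Put $a=\langle K_\mu\rangle$ and $b=\langle K_\mu^2\rangle-a^2$. For a diagonal matrix $Y$ define
\[
\Pi(z)=(z-\mu)^2-a(z-\mu)+t-b,\qquad S_Y=\langle Y\Pi(K)\rangle-tW^{-1}\Tr Y .
\]
For real diagonal $Y$, let $\partial_Y$ be the derivative at $\sigma=0$ along the flow $v\mapsto e^{\sigma Y/2}v/\|e^{\sigma Y/2}v\|$. Thus $\partial_Y\langle Y'\rangle=\langle YY'\rangle-\langle Y\rangle\langle Y'\rangle$ for diagonal $Y'$. The flow has Jacobian $\det e^{\sigma Y}/\langle e^{\sigma Y}\rangle^W$, so its divergence is $\Tr Y-W\langle Y\rangle$. Also
\[
\partial_Y\big(\langle K_\mu^2\rangle-\tfrac12a^2\big)=\langle Y(K_\mu^2-aK_\mu-b)\rangle .
\]
Integration by parts in (\ref{dens}) therefore gives, for smooth $\varphi$,
\begin{equation}\label{ibp}
\nu(S_Y\varphi)=\frac tW\,\nu\big(\partial_Y\varphi+\varphi\,\partial_Y\log P\big).
\end{equation}

Write $[Y]=\|Y\psi\|=(\sum Y_{ii}^2r_i)^{1/2}$. Since $1+|k_i-\mu|\le C|k_i-w|$, the Cauchy--Schwarz inequality gives
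\begin{gather*}
|\langle Y\rangle|+|\langle YK_\mu\rangle|\le C[Y],\qquad |\langle YK_\mu^2\rangle|\le CR[Y],\qquad |a|\le CR,\qquad |b|\le CR^2,\\
|\partial_Ya|\le CR[Y],\qquad |\partial_Yb|+|\langle Y\Pi(K)\rangle|\le CR^2[Y],\qquad |\langle Y^2\Pi(K)\rangle|\le CR^2[Y]^2 .
\end{gather*}
Hence
\[
|\partial_YS_Y|=\big|\langle Y^2\Pi(K)\rangle-\langle Y\rangle\langle Y\Pi(K)\rangle-\langle YK_\mu\rangle\partial_Ya-\langle Y\rangle\partial_Yb\big|\le CR^2[Y]^2 .
\]
Lemma \ref{l:P}, with $\dot v=\frac12(Y-\langle Y\rangle)v$, gives $|\partial_Y\log P|\le C\sqrt W R[Y]$. Taking $\varphi=S_Y^3$ in (\ref{ibp}) and applying H\"older's inequality, we obtain $\|S_Y\|_4\le CW^{-1/2}\|R[Y]\|_4$. By (\ref{tail}) and the bound $[Y]\le R\|Y\|$, this implies
\begin{equation}\label{S}
\|S_Y\|_4\le CW^{-1/2}\Big(\sum_iY_{ii}^2\|r_i\|_2\Big)^{1/2}+Ce^{-cW}\|Y\| .
\end{equation}

\subsection{Three choices of $Y$}

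First take for $Y$ the real and imaginary parts of $G$. For these $[Y]\le1$, so the bound preceding (\ref{S}) gives $\|S_G\|_4\le CW^{-1/2}$. From $\Pi(z)=(z-w)(z+w-2\mu-a)+\Pi(w)$ we get
\[
S_G=w-\mu+\Pi(w)\langle G\rangle-tf=\Pi(w)\langle G\rangle+O(\eps).
\]
Moreover $\Im\langle G\rangle=(\Im w)\|Gv\|^2\ge(\Im w)/\|\psi\|^2$. Hence $|\Pi(w)|\le CR^2(|S_G|+\eps)$. The polynomial $\Pi(z)-(z-w)(z-\bar w)$ is real, has degree at most one, and equals $\Pi(w)$ at $z=w$. Its coefficients are therefore $O(|\Pi(w)|)$, and
\[
\eta:=\max_i\Big|\frac{\Pi(k_i)}{|k_i-w|^2}-1\Big|\le CR^2(|S_G|+\eps).
\]
If $\delta$ is small enough, then $\eta>1/2$ and $R\le R_0$ force $|S_G|\ge c$. Using (\ref{tail}), we obtain
\begin{equation}\label{eta}
\|\eta\|_2\le C(\eps+W^{-1/2}),\qquad \nu\{\eta>1/2\}\le CW^{-2}.
\end{equation}
By the definition of $\eta$, for every diagonal $Y\ge0$,
\begin{equation}\label{SY}
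\Big|\sum_iY_{ii}\Big(r_i-\frac tW\Big)\Big|\le|S_Y|+\eta\sum_iY_{ii}r_i .
\end{equation}

Next let $Y$ be the projection onto the $i$th coordinate. By (\ref{SY}), $r_i\le2|S_Y|+2/W$ when $\eta\le1/2$, and in any case $r_i\le R^2$. So (\ref{tail}), (\ref{S}) and (\ref{eta}) give $\|r_i\|_2\le C/W+CW^{-1/2}\|r_i\|_2^{1/2}$, that is,
\begin{equation}\label{r}
\|r_i\|_2\le C/W .
\end{equation}

Finally take $Y=\mathrm{diag}\{Q_{ii}\}$. By (\ref{S}) and (\ref{r}), $\|S_Y\|_4\le Cq$. Then (\ref{eta}), (\ref{SY}) and (\ref{r}) give
\[
\Big\|\sum_iQ_{ii}r_i-p\Big\|_1\le Cq+C(\eps+W^{-1/2})p .
\]
Under $\nu$ the phases of the $\psi_i$ are independent and uniform, given $\mu$ and the moduli. Hence the off-diagonal part of $(Q\psi,\psi)$ satisfies
\[
\Big\|\sum_{i\ne j}Q_{ij}\bar\psi_i\psi_j\Big\|_2^2=\sum_{i\ne j}|Q_{ij}|^2\nu(r_ir_j)\le Cq^2 .
\]
The last two bounds prove the lemma. \hfill$\square$

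\section{Proof of Theorem \ref{t:sine}}\label{s:sine}

The result of \cite{Sh} assumes that the spectral measure of $K$ has a compactly supported limit. We know only one value of $F=F_K$, so we give the argument. Let $k_i$ be the eigenvalues of $K$, and put
\[
\Phi(z)=\frac{z^2}{2t}+\frac1W\sum_i\log(z-k_i),\qquad \sigma(z)=\frac1W\sum_i\frac1{|k_i-z|^2},
\]
so that $\Phi'(z)=z/t-F(z)$ and $\Im\Phi'(z)=(1/t-\sigma(z))\Im z$. By the formula of Br\'ezin--Hikami and Johansson \cite{BH,Jo}, the points $W\mu_\alpha$ form a determinantal process with kernel
\begin{equation}\label{BHJ}
\mathcal K(u,u')=\frac1{(2\pi i)^2t}\oint_\gamma dz\int_\Gamma d\zeta\ \frac{e^{W(\Phi(\zeta)-\Phi(z))+(uz-u'\zeta)/t}}{\zeta-z}.
\end{equation}
Here $\gamma$ encircles all $k_i$ counterclockwise, and $\Gamma$ is an upward vertical line to the right of $\gamma$.

\subsection{The saddle point and the contours}

By assumption $\Phi'(w)\to0$ and $\sigma(w)\to1/t$. Hence
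\[
\Re\Phi''(w)=\frac2W\sum_i\Big(\Im\frac1{k_i-w}\Big)^2+o(1)\ge2(\Im F(w))^2+o(1)\ge c .
\]
Since $\Phi'''$ is bounded near $w$, Rouch\'e's theorem provides a zero $z_0=x_0+iy_0$ of $\Phi'$ with $z_0\to w$. It satisfies $\sigma(z_0)=1/t$.

On the vertical line through $z_0$, Jensen's inequality gives, with $\tau=(y^2-y_0^2)/t$,
\begin{equation}\label{vert}
\begin{split}
\Re\big(\Phi(x_0+iy)-\Phi(z_0)\big)&=-\frac\tau2+\frac1{2W}\sum_i\log\Big(1+\frac{t\tau}{|k_i-z_0|^2}\Big)\\
&\le\frac{\log(1+\tau)-\tau}2\le-c(|y|-y_0)^2 .
\end{split}
\end{equation}

To choose $\gamma$, define $y(x)=\inf\{y>0:\sigma(x+iy)\le1/t\}$. This function is continuous, has compact support, and satisfies $y\le\sqrt t$, $y(k_i)>0$ and $y(x_0)=y_0$. It takes each positive value at most $2W$ times, so its total variation is at most $2W\sqrt t$. Let $\gamma$ be the boundary of the region $\{x+iy:|y|<y(x)\}$.

At a point $z=x+iy(x)$ we have $\sigma(z)\le1/t$, and $\Phi'(z)$ is real. Put $a_i=(k_i-z)^{-1}$ and $b_i=(k_i-z_0)^{-1}$. Then $\Phi'(z)=(z-z_0)\lambda$ with $\lambda=1/t-W^{-1}\sum a_ib_i$. We have $|\lambda|\le2/t$ and
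\[
\Re\lambda\ge\frac1{2W}\sum_i|a_i-\bar b_i|^2\ge\frac12\big|F(z)-\overline{F(z_0)}\big|^2\ge\frac12(\Im F(z_0))^2\ge c .
\]
Multiplying $\Phi'(z)=(z-z_0)\lambda$ by $\bar z-\bar z_0$ and taking real parts, we get $(x-x_0)\Phi'(z)\ge c|z-z_0|^2$. Since $|\Phi'(z)|\le2|z-z_0|/t$, and since $d\,\Re\Phi=\Phi'(z)\,dx$ along the curve, it follows that
\begin{equation}\label{hor}
|z-z_0|\le C|x-x_0|,\qquad \Re\big(\Phi(z)-\Phi(z_0)\big)\ge c(x-x_0)^2 .
\end{equation}
In particular, $y(x)\ge y_0/2$ for $|x-x_0|\le c$. There $|\partial_x\sigma|\le C$ and $-\partial_y\sigma\ge2y\sigma^2\ge c$, so $|y'(x)|\le C$. The lower half of $\gamma$ is symmetric to the upper half.

\subsection{The limit of the kernel}

Move $\Gamma$ to the line $\Re\zeta=x_0$. For $z\in\gamma$ with $\Re z>x_0$ we cross the pole $\zeta=z$. The residues contribute
\begin{equation}\label{res}
\frac1{2\pi it}\int_{\bar z_0}^{z_0}e^{(u-u')z/t}dz=e^{(u-u')x_0/t}\,\frac{\sin((u-u')y_0/t)}{\pi(u-u')}.
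\end{equation}
In the remaining double integral write $\zeta=x_0+iy$ and $x=\Re z$. The first bound of (\ref{hor}) gives $|\zeta-z|\ge c\big(|x-x_0|+\big||y|-y_0\big|\big)$. For bounded $u,u'$, by (\ref{vert}) and (\ref{hor}), this integral is at most
\[
C\oint_\gamma|dz|\int_{\mathbb R}dy\ \frac{e^{-cW(x-x_0)^2-cW(|y|-y_0)^2+C|x-x_0|}}{|x-x_0|+\big||y|-y_0\big|}.
\]
The part with $|x-x_0|\le c$ is $O(W^{-1/2})$, since there $|dz|\le C\,dx$. The rest is $O(We^{-cW})$, by the bound on the variation of $y(x)$. The exponential factor in (\ref{res}) cancels in determinants, and $y_0/t\to\Im m=\pi\rho(E)$. Rescaling by $\rho(E)$ completes the proof. \hfill$\square$

\section{Auxiliary results}

\subsection{Proof of Lemma \ref{l:apr}}\label{s:apr}

Put
\[
d=\min_{\|v\|=1}\big(\|(K+A)v\|+\|B^*v\|\big).
\]
Let $(v_1,v_2)$ be a unit vector whose image under $\cH$ has norm $\sigma=\|\cG\|^{-1}$. The imaginary part of the quadratic form of $\cH$ gives $\|v_2\|^2\le C\sigma$. If $\sigma\le c$, then $\|v_1\|\ge1/2$, and the two rows of $\cH$ give $d\le C(1+\|B\|)\sqrt\sigma$. Thus $\|\cG\|\le C+C(1+\|B\|)^2d^{-2}$, and it suffices to prove
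\begin{equation}\label{small}
\Prob\{d\le\tau\}\le(C\tau)^{W-1},\qquad 0<\tau\le c .
\end{equation}

The event $\|A\|+\|B\|>\tau^{-1/4}$ has probability at most $e^{-cW\tau^{-1/2}}\le\tau^W$. Outside this event, if $d\le\tau$, then the minimizer lies in the deterministic set
\[
\{v:\|v\|=1,\ \|Kv\|\le2\tau^{-1/4}\}.
\]
In the norm $\|v\|+\|Kv\|$ this set lies in a ball of radius $3\tau^{-1/4}$. So it contains a $\tau^{5/4}$-net for this norm with at most $(C\tau^{-3/2})^{2W}$ points. The point $v$ of the net nearest to the minimizer satisfies $\|(K+A)v\|+\|B^*v\|\le2\tau$.

For a fixed unit vector $v$, the vectors $Av$ and $B^*v$ are independent Gaussian vectors in real spaces of dimensions $2W-1$ and $2W$, with covariances at least $c/W$. The last inequality therefore has probability at most $(C\tau)^{4W-1}$. A union bound gives (\ref{small}). \hfill$\square$

\subsection{Proof of Lemma \ref{l:P}}\label{s:P}

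Let $A'=A|_{v^\perp}$, and put $\mathcal Z(Y)=\E\det^2(Y+A')$ for Hermitian $Y$ on $v^\perp$. For a unit vector $e\in v^\perp$ we can write
\[
\det(Y+A'+\sigma ee^*)=\alpha_0+\alpha_1(\sigma+\xi).
\]
Here $\xi=(A'e,e)$ is a centered Gaussian variable of variance $t/W$, independent of the real variables $\alpha_0,\alpha_1$. Hence
\[
\Big|\frac d{d\sigma}\mathcal Z(Y+\sigma ee^*)\Big|_{\sigma=0}=2|\E\alpha_0\alpha_1|\le\sqrt{W/t}\ \E\Big(\alpha_0^2+\frac tW\alpha_1^2\Big)=\sqrt{W/t}\,\mathcal Z(Y).
\]
By linearity and the spectral theorem, the derivative of $\log\mathcal Z$ in any Hermitian direction is at most $\sqrt{W/t}$ times the trace norm of that direction.

Now let $U_\sigma=\exp\{\sigma(\dot vv^*-v\dot v^*)\}$. The curve $U_\sigma v$ has velocity $\dot v$ at $\sigma=0$. By unitary invariance of $A$, we have $P(\mu,U_\sigma v)=\mathcal Z\big((U_\sigma^*K_\mu U_\sigma)|_{v^\perp}\big)$. At $\sigma=0$ the derivative of the argument of $\mathcal Z$ is the compression of $-(K_\mu v)\dot v^*-\dot v(K_\mu v)^*$, whose trace norm is at most $2\|K_\mu v\|\,\|\dot v\|$. \hfill$\square$

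\begin{thebibliography}{99}

\bibitem{Bi} Biane, P.: On the free convolution with a semi-circular distribution. Indiana Univ. Math. J. \textbf{46}, 705--718 (1997)

\bibitem{BEYY} Bourgade, P., Erd\H{o}s, L., Yau, H.-T., Yin, J.: Universality for a class of random band matrices. Adv. Theor. Math. Phys. \textbf{21}, 739--800 (2017)

\bibitem{BYY} Bourgade, P., Yau, H.-T., Yin, J.: Random band matrices in the delocalized phase, I: Quantum unique ergodicity and universality. Comm. Pure Appl. Math. \textbf{73}, 1526--1596 (2020)

\bibitem{BH} Br\'ezin, E., Hikami, S.: Correlations of nearby levels induced by a random potential. Nucl. Phys. B \textbf{479}, 697--706 (1996)

\bibitem{CMI} Casati, G., Molinari, L., Izrailev, F.: Scaling properties of band random matrices. Phys. Rev. Lett. \textbf{64}, 1851--1854 (1990)

\bibitem{Dr} Drogin, R.: Localization of one-dimensional random band matrices. Preprint (2025)

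\bibitem{ER} Erd\H{o}s, L., Riabov, V.: The zigzag strategy for random band matrices. Preprint (2025)

\bibitem{FZ} Fan, J., Zou, G.: Poisson statistics of one-dimensional random band matrices. arXiv:2609.23389

\bibitem{Fy} Fyodorov, Y.V.: Kac--Rice inspired approach to non-Hermitian random matrices. arXiv:2506.21058

\bibitem{FM} Fyodorov, Y.V., Mirlin, A.D.: Scaling properties of localization in random band matrices: a $\sigma$-model approach. Phys. Rev. Lett. \textbf{67}, 2405--2409 (1991)

\bibitem{FSS} Fyodorov, Y.V., Shcherbina, M., Shcherbina, T.: Eigenvector occupation statistics and extremes in the Rosenzweig--Porter model. arXiv:2611.12858

\bibitem{GR} Ghosal, P., Remy, G.: Quantum unique ergodicity and the critical crossover for 1-d Gaussian band matrices. arXiv:2611.15085

\bibitem{Jo} Johansson, K.: Universality of the local spacing distribution in certain ensembles of Hermitian Wigner matrices. Commun. Math. Phys. \textbf{215}, 683--705 (2001)

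\bibitem{PS} Pastur, L., Shcherbina, M.: Eigenvalue Distribution of Large Random Matrices. American Mathematical Society (2011)

\bibitem{PSSS} Peled, R., Schenker, J., Shamis, M., Sodin, S.: On the Wegner orbital model. Int. Math. Res. Not. \textbf{2019}, 1030--1058; arXiv:1608.02922

\bibitem{Sc} Schenker, J.: Eigenvector localization for random band matrices with power law band width. Commun. Math. Phys. \textbf{290}, 1065--1097 (2009)

\bibitem{SS} Shcherbina, M., Shcherbina, T.: Universality for 1d random band matrices. Commun. Math. Phys. \textbf{385}, 667--716 (2021); arXiv:1910.02999

\bibitem{Sh} Shcherbina, T.: On universality of bulk local regime of the deformed Gaussian unitary ensemble. arXiv:0804.2116

\bibitem{Sm} Smith, F.T.: Lifetime matrix in collision theory. Phys. Rev. \textbf{118}, 349--356 (1960)

\bibitem{vSW} von Soosten, P., Warzel, S.: Random characteristics for Wigner matrices. Electron. Commun. Probab. \textbf{24} (2019)

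\bibitem{We} Wegner, F.J.: Disordered system with $n$ orbitals per site: $n=\infty$ limit. Phys. Rev. B \textbf{19}, 783--792 (1979)

\bibitem{YY} Yau, H.-T., Yin, J.: Delocalization of one-dimensional random band matrices. arXiv:2501.01718

\end{thebibliography}

\end{document}
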